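# Unbiased Estimation of Polynomial Functionals in Linear Models with Many Regressors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study estimation of polynomial functions of the coefficients in a linear regression with a fixed design, many regressors, and independent errors whose distributions are unknown and unequal. Leave-out methods solve this problem for quadratic functions. We solve it for every degree $k$. If the regression function is bounded and the largest leverage $h$ stays below $1/(k-1)$, every polynomial of degree $k$ has an unbiased estimator with variance of the same order as under normal errors of known variance. The threshold is sharp. We find the smallest attainable variance, and we show that Hoeffding's formula for U-statistics bounds it in every design below the threshold. A second estimator needs no bound on the regression function and is efficient whenever $k^2h\to0$. It yields a minimax-rate estimator of the distribution of the effects in a general linear model. All variance bounds hold in finite samples and use only second moments of the errors.

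## 1 Introduction

Linear models with many fixed effects are a standard tool for measuring differences between workers, firms, teachers and places. Each effect is estimated from a handful of observations, so interest centers on summaries such as the variance, skewness or distribution of the effects. These summaries are nonlinear, and plugging in least squares estimates gives a bias that persists in large samples. The bias depends on the error distributions, which are unknown and may differ from one observation to the next.

This paper shows how to remove the bias exactly for any polynomial summary, and it determines what the removal costs in variance. The conditions we place on the design involve one number, the largest leverage.

The quadratic case is well understood. Kline, Saggio and Sølvsten (2020) estimate any quadratic form without bias, and they control the variance when the leverages are bounded away from one. Existing methods for higher degrees rely on additional structure, such as a parametric likelihood, replicated observations, or a division of the sample into parts that each identify all the effects. To our knowledge, it has remained open which condition on a general design replaces "leverage below one", and whether ignorance of the errors must reduce efficiency.

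The paper makes three contributions.

1. In Sections 5 and 6, we show that the condition for degree $k$ is leverage below $1/(k-1)$. Below this threshold, we construct an unbiased estimator whose variance, for bounded regression functions, is optimal up to a factor free of the dimensions. At the threshold, consistent estimation can be impossible. The main tool is a sharp inequality for polynomials on a subspace.

2. In Section 7, we construct a translation equivariant estimator for leverage below $1/(2k-2)$. Its worst-case variance is within a factor $1+O(k^2h)$ of the optimum as $k^2h\to0$, uniformly over designs, polynomials and coefficient values.

3. In Section 8, we let the degree grow and estimate the whole distribution of the effects. The minimax rate known for replicated binary observations turns out to be attainable in arbitrary designs with arbitrary errors of bounded variance.

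The proofs are in the supplement.

## 2 Illustrative Examples

### 2.1 Grouped Data

Suppose there are $J$ groups of $T$ observations, and the observations in group $r$ have mean $\theta_r$. We call this the *balanced layout*. All leverages equal $1/T$.

For $k\le T$, the average of all products of $k$ distinct observations from group $r$ is unbiased for $\theta_r^k$. This is a U-statistic. Write $g(\theta)=\theta^k$. If the errors have variance $\sigma^2$, the formula of Hoeffding (1948) gives its variance as
$$
\sum_{j=1}^k \frac{\sigma^{2j}\,g^{(j)}(\theta_r)^2}{j!\,T^j}\ \prod_{l=0}^{j-1}\Big(1-\frac lT\Big)^{-1}. \tag{1}
$$
Without the products, this is the smallest variance of an unbiased estimator under normal errors of known variance.

A general design has no groups and no replicates. We will see that the analogue of (1), with $h$ in place of $1/T$, nevertheless bounds the optimal variance.

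### 2.2 Skewness and Kurtosis of Firm Effects

In the model of Abowd, Kramarz and Margolis (1999), a worker who moves from firm $r$ to firm $s$ has expected wage change $\theta_s-\theta_r$. The movers form the edges of a connected multigraph on $J$ firms, and the leverage of a mover is the effective resistance of that edge. Normalize the effects to sum to zero. Suppose that the effects and error variances are bounded, and that the spectral gap of the graph Laplacian is bounded away from zero.

Theorem 6.2 and the bound (5) then give an unbiased estimator of $J^{-1}\sum_r\theta_r^3$ with variance $O(1/J)$, provided that the resistances are at most a constant below $1/2$. For the fourth moment, the constant must be below $1/3$. The number of movers per firm may stay bounded.

## 3 Related Work

Unbiased estimation under unrestricted heteroskedasticity goes back to Hartley, Rao and Kiefer (1969) and Rao (1970). Their approach, which Cattaneo, Jansson and Newey (2018) analyze for leverage below $1/2$, gives the case $k=2$ of our equivariant estimator. The closest earlier paper is Kline, Saggio and Sølvsten (2020), whose conditions on the leverages and the regression function are the case $k=2$ of ours. Anatolyev and Sølvsten (2023) leave out three observations to estimate the variance of a quadratic statistic.

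Several recent papers go beyond quadratic forms. Kline (2025) packs spanning trees in a two-way model and multiplies the resulting independent estimates, which gives unbiased estimators of as many moments as there are trees. Bonhomme, Jochmans and Weidner (2024) construct corrections of any order in likelihood models. Bonhomme, Jochmans, Newey and Weidner (2026) do so in moment-condition models, using independent copies of the data. Fan, Shen, Wang and Wu (2026) estimate the moments of a prior for the coefficients, and the preprint arXiv:2612.26386 applies Hermite corrections to coefficient estimates in proportional dimension. Our results concern a fixed design and fixed coefficients, and they include lower bounds.

Sample splitting is available in general designs when $kh$ is small, by the theorem of Marcus, Spielman and Srivastava (2015). It does not give our results. Even a perfectly balanced split into $k$ parts inflates the highest-order variance term by $k^k/k!$. Moreover, we allow designs with $p$ regressors and fewer than $kp$ observations, where $k$ disjoint identifying subsamples cannot exist.

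We use several known techniques. Harshaw, Sävje and Wang (2022) estimate quadratic functionals in randomized experiments by making them linear on a tensor product and taking a Riesz representor for an inner product built from observable products. Definition 1 uses this device in every degree. Lemma S2 is a discrete version of the $L^2$ method of Hörmander (1965). Schramm and Weitz (2015) recover a symmetric tensor on an unknown subspace from its entries with distinct indices when $4kh<1$. Theorem 5.1 is a sharp stability bound for the easier problem with a known subspace.

Tian, Kong and Valiant (2017) and Vinayak, Kong, Valiant and Kakade (2019) found the minimax rate for the distribution of the effects in the balanced layout with binary outcomes. The lower bound in Section 8 is essentially theirs. The upper bound uses Chebyshev moment matching as analyzed by Musco, Musco, Rosenblatt and Singh (2025).

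## 4 The Framework

### 4.1 Model and Estimands

Let $L\subseteq\mathbb R^n$ be the column space of the design matrix, of dimension $p\geq1$. Let $P$ be the orthogonal projection onto $L$, and let $h=\max_iP_{ii}$ be the largest leverage.

**Assumption 1.** The outcomes $Y_1,\dots,Y_n$ are independent with variances at most $\sigma^2$, and $\mu=\mathrm E[Y]$ belongs to $L$.

We write $\mathcal P(\mu,\sigma)$ for the set of such distributions. The estimand is $f(\mu)$, where $f$ is a polynomial on $L$ of degree at most $k$. This covers every polynomial in identified coefficients. An estimator is *unbiased* if its mean is $f(\mu)$ under every distribution in $\mathcal P(\mu,\sigma)$, for all $\mu\in L$ and $\sigma>0$.

### 4.2 Polynomial Spaces

We give the polynomials on $\mathbb R^n$ the Fischer inner product, in which distinct monomials are orthogonal and $\|x^\alpha\|^2=\alpha!$. Multiplication by $v\cdot x$ is adjoint to the directional derivative $\partial_v$, and $\langle(v\cdot x)^j,(w\cdot x)^j\rangle=j!\,(v\cdot w)^j$. If $F$ is homogeneous of degree $j$, Euler's identity and the Cauchy–Schwarz inequality give
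$$
\sum_{i=1}^n\|\partial_iF\|^2=j\|F\|^2,\qquad \|\partial_vF\|^2\le j\,|v|^2\,\|F\|^2. \tag{2}
$$

Two subspaces are central. The *estimand space* $\mathcal S$ consists of the polynomials with $f(x)=f(Px)$, and we identify it with the polynomials on $L$. The orthogonal projection onto $\mathcal S$ is $(\Pi F)(x)=F(Px)$.

The *multiaffine space* $\mathcal A$ is spanned by the monomials $x_S=\prod_{i\in S}x_i$ for $S\subseteq[n]$. The orthogonal projection $A$ onto $\mathcal A$ deletes all other monomials. We write $\mathcal S_j$ and $\mathcal A_j$ for the homogeneous parts of degree $j$, and $\partial_S=\prod_{i\in S}\partial_i$.

If $f\in\mathcal S_j$, then $\partial_if=\partial_{Pe_i}f\in\mathcal S_{j-1}$. Since $|Pe_i|^2=P_{ii}$, it follows from (2) that
$$
\|\partial_if\|^2\le jh\,\|f\|^2. \tag{3}
$$

### 4.3 Multiaffine Estimators

Let $F_{\mu,j}$ denote the part of $x\mapsto F(\mu+x)$ that is homogeneous of degree $j$.

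**Lemma 4.1.** *If $F\in\mathcal A$ and $\Pi F=f$, then $F(Y)$ is unbiased, and*
$$\operatorname{Var}F(Y)\le\sum_{j\ge1}\sigma^{2j}\|F_{\mu,j}\|^2.$$
*Equality holds when every outcome has variance $\sigma^2$.*

We compare variances with the quantities
$$
s_j=\sigma^{2j}\|f_{\mu,j}\|^2=\frac{\sigma^{2j}}{j!}\sum_{i_1,\dots,i_j}\big(\partial_{i_1}\cdots\partial_{i_j}f(\mu)\big)^2 .
$$
We call $\sum_{j=1}^ks_j$ the *Gaussian benchmark*. It is the variance of the classical Hermite estimator, which is best unbiased when the errors are known to be $N(0,\sigma^2)$.

## 5 The Minimum-Norm Estimator

Lemma 4.1 reduces our task to extending $f$ from $L$ to a multiaffine polynomial with small derivatives.

### 5.1 A Birthday Inequality

The first step is to show that deleting the monomials with a repeated variable cannot remove too much of a polynomial in $\mathcal S$. Define
$$
b_j=\prod_{l=0}^{j-1}(1-lh).
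$$
When $h=1/T$, this is the probability that $j$ people have distinct birthdays in a year of $T$ days.

**Theorem 5.1.** *If $(j-1)h<1$, then $\|Af\|^2\ge b_j\|f\|^2$ for every $f\in\mathcal S_j$. Equality holds in the balanced layout for linear combinations of $j$th powers of the group means.*

A union bound over pairs of indices gives only the constant $1-\binom j2h$, which is useless once $j$ is of order $h^{-1/2}$. The theorem remains informative up to order $1/h$.

### 5.2 Definition and Unbiasedness

Let $G=\Pi A$, viewed as a self-adjoint operator on $\mathcal S_j$. By Theorem 5.1, its eigenvalues lie in $[b_j,1]$. Thus $\langle Ag,Ag'\rangle$ is an inner product on $\mathcal S_j$, and $G^{-1}f$ is the Riesz representor of the functional $\langle f,\cdot\rangle$ for that inner product.

**Definition 1.** Suppose $(k-1)h<1$. For $f\in\mathcal S_j$ with $j\le k$, let $Rf=AG^{-1}f$, and extend $R$ linearly. The *minimum-norm estimator* of $f(\mu)$ is $(Rf)(Y)$.

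**Lemma 5.2.** *We have $\Pi Rf=f$, so the estimator is unbiased. For $f\in\mathcal S_j$ and $H\in\mathcal A_j$ with $j\le k$,*
$$
\|f\|^2\le\|Rf\|^2\le\frac{\|f\|^2}{b_j},\qquad \|H\|^2=\|R\Pi H\|^2+\|H-R\Pi H\|^2. \tag{4}
$$

The identity in (4) shows that $Rf$ has the smallest norm among multiaffine extensions of $f$. Computing it requires a linear system of size $\binom{p+j-1}{j}$ in each degree $j$, with condition number at most $1/b_j$.

If $(2k-1)h<1$, the construction also applies to $f^2$. In that case $(Rf)(Y)^2-(R(f^2))(Y)$ is an exactly unbiased estimator of the variance of $(Rf)(Y)$.

## 6 Precision and Consistency

### 6.1 The Optimal Variance

Define the optimal variance at $\mu$ by
$$
V_*=\inf_{\varphi\text{ unbiased}}\ \sup_{\mathcal P(\mu,\sigma)}\operatorname{Var}\varphi(Y).
$$
The infimum includes all measurable unbiased estimators, even those tailored to the given $\mu$.

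**Theorem 6.1.** *If $(k-1)h<1$, then $V_*=\sum_{j=1}^k\sigma^{2j}\|Rf_{\mu,j}\|^2$. Consequently,*
$$
\sum_{j=1}^ks_j\ \le\ V_*\ \le\ \sum_{j=1}^k\frac{s_j}{b_j}.
$$
*The upper bound is attained in the balanced layout whenever $f$ is a sum of polynomials in single group means.*

The upper bound is Hoeffding's formula (1). Relative to the Gaussian benchmark, the balanced layout is therefore the hardest design with leverage at most $1/T$.

### 6.2 Attaining the Bound

The estimator that attains $V_*$ depends on the unknown $\mu$. The minimum-norm estimator does not, and it comes close when the regression function is bounded.

**Theorem 6.2.** *Suppose $(k-1)h<1$, and let $\lambda=2k^{3/2}\sqrt h\,|\mu|_\infty/(b_k\sigma)$. Under Assumption 1,*
$$
\operatorname{Var}(Rf)(Y)\le V_*+(\lambda+\lambda^2+\dots+\lambda^{k-1})^2\sum_{j=2}^ks_j .
$$

Fix $k$ and a bound on $|\mu|_\infty/\sigma$. The variance is then at most a constant times the Gaussian benchmark whenever $h\le h_0<1/(k-1)$. It is at most $(1+O(h))V_*$ as $h\to0$. The constants do not depend on $n$, $p$ or $f$.

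### 6.3 The Leverage Threshold

Consider effects $\theta_r=c_r\cdot\mu$, where $c_1,\dots,c_J\in L$ are not all zero. Let $\Gamma_{rs}=c_r\cdot c_s$, so that $\Gamma$ is the covariance matrix of the least squares estimates under unit error variances. Define
$$
v=\max_r\Gamma_{rr},\qquad J_*=Jv/\|\Gamma\|_{\mathrm{op}}.
$$
One can read $J_*$ as the effective number of independently estimated effects.

Let $f(\mu)=J^{-1}\sum_rg(\theta_r)$ for a polynomial $g$. By Schur's inequality, the entrywise $j$th power of $\Gamma$ has operator norm at most $v^{j-1}\|\Gamma\|_{\mathrm{op}}$. Hence
$$
s_j=\frac{\sigma^{2j}}{j!\,J^2}\sum_{r,s}g^{(j)}(\theta_r)\,g^{(j)}(\theta_s)\,(\Gamma_{rs})^j\ \le\ \frac{(\sigma^2v)^j}{j!\,J_*}\max_r g^{(j)}(\theta_r)^2. \tag{5}
$$
For the regression values $\theta_i=\mu_i$, we have $\Gamma=P$, $v=h$ and $J_*=nh$.

**Corollary 6.3.** *Let $k\ge2$, $|\mu|_\infty\le1$ and $\sigma=1$, and consider the estimand $n^{-1}\sum_i\mu_i^k$.*

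*(a) In every design with $h\le h_0<1/(k-1)$, the minimum-norm estimator has mean square error at most $C(k,h_0)/n$.*

*(b) In the balanced layout with $h=1/(k-1)$, no estimator, biased or unbiased, is uniformly consistent as $n\to\infty$.*

## 7 An Equivariant Estimator

The bound in Theorem 6.2 deteriorates when $\mu$ is large relative to the noise, and also when $k$ is large. We address both problems with an extension that commutes with translations along $L$.

Fix an orthonormal basis $u_1,\dots,u_p$ of $L$, and write $\ell_a=u_a\cdot x$ and $D_a=\partial_{u_a}$. The gradient $DF=(D_aF)_a$ maps $\mathcal A_j$ to $\mathcal A_{j-1}^p$. Its adjoint is $D^*\eta=A\sum_a\ell_a\eta_a$. Let $B=D^*D$, and let $B^+$ be its pseudoinverse.

**Definition 2.** Let $U_0$ be the identity on constants. For $f\in\mathcal S_j$, define recursively
$$
U_jf=B^+D^*\big(U_{j-1}D_af\big)_{a=1}^p .
$$
Let $U$ act as $U_j$ in degree $j$. The *equivariant estimator* of $f(\mu)$ is $(Uf)(Y)$.

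Thus $U_jf$ is the least squares solution of the equations $D_aF=U_{j-1}D_af$. The next theorem shows that these equations hold exactly and that their solution is small.

**Theorem 7.1.** *Suppose $2(k-1)h<1$. Then $(Uf)(Y)$ is unbiased, $(Uf)_{\mu,j}=U_jf_{\mu,j}$ for every $\mu\in L$, and under Assumption 1,*
$$
\operatorname{Var}(Uf)(Y)\le\sum_{j=1}^k\|U_j\|_{\mathrm{op}}^2\,s_j .
$$
*For $1\le j\le k$, the operator norms satisfy*
$$
\|U_j\|_{\mathrm{op}}^2\le j!\prod_{l=0}^{j-1}(1-2lh)^{-1}, \tag{6}
$$
*and, if $\tfrac94(j-1)h<1$,*
$$
\|U_j\|_{\mathrm{op}}\le\big(1-\tfrac94(j-1)h\big)^{-(j-1)}. \tag{7}
$$

Expanding around the fitted values shows that the estimator is the plug-in estimator with a correction built from the residuals:
$$
(Uf)(Y)=f(PY)+\sum_{j=2}^k(U_jf_{PY,j})(Y-PY).
$$

**Corollary 7.2.** *If $(k-1)h\le2/9$, then for every $\mu\in L$ and every distribution in $\mathcal P(\mu,\sigma)$,*
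$$
\operatorname{Var}(Uf)(Y)\le\sum_{j=1}^ke^{9(j-1)^2h}s_j\le e^{9(k-1)^2h}\,V_* .
$$

In the balanced layout, Theorem 6.1 forces the factor $1/b_j\ge e^{j(j-1)h/2}$ on $s_j$. The exponents in the first inequality are therefore optimal up to a constant.

## 8 The Distribution of the Effects

Let $\nu$ be the empirical distribution of the effects $\theta_1,\dots,\theta_J$ from Section 6.3, and let $W_1$ be the Wasserstein distance. The empirical distribution of the least squares estimates can have error of order $\sigma\sqrt v$. Because (7) controls growing degrees, we can do better.

**Theorem 8.1.** *There are absolute constants $C,c,J_0>0$ such that the following hold.*

*(a) Suppose $J_*\ge2$. There is an estimator $\hat\nu$, depending on $\sigma$, such that whenever Assumption 1 holds and $\max_r|\theta_r|\le1$,*
$$
\mathrm E\,W_1(\hat\nu,\nu)\le C\Big(h+\sigma\sqrt{\frac{v}{\log J_*}}+\frac1{\sqrt{J_*}}\Big).
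$$

*(b) In the balanced layout with $J\ge J_0$ groups and outcomes in $\{-1,1\}$, every estimator has worst-case risk at least $c\,\big(T^{-1}+(T\log J)^{-1/2}\big)$.*

The balanced layout has $h=v=1/T$ and $J_*=J$, so the bounds match when $\sigma=1$ and $T\le J/\log J$. In this range, the minimax rate over all designs with $h,v\le1/T$ and $J_*\ge J$ equals the rate for replicated binary outcomes.

## 9 Concluding Remarks

Polynomial functionals of a linear model can be estimated without bias, with no model for the errors, up to a degree set by the largest leverage. The cost in variance vanishes with the leverage.

Some questions are left open. We do not know the largest leverage at which a variance bound uniform in $\mu$ is possible. Our results place it between $1/(2k-2)$ and $1/(k-1)$. We also have not shown that a single estimator achieves Hoeffding's exact constants at every $\mu$.

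Both estimators take $n^{O(k)}$ arithmetic operations, so large applications will need approximations. Limit distributions and dependent errors are not treated here.

## References

Abowd, J., Kramarz, F. and Margolis, D. (1999). High wage workers and high wage firms. *Econometrica*, 67.

Anatolyev, S. and Sølvsten, M. (2023). Testing many restrictions under heteroskedasticity. *Journal of Econometrics*, 236.

Bonhomme, S., Jochmans, K., Newey, W. and Weidner, M. (2026). Higher-order Neyman orthogonality in moment-condition models. arXiv:2605.10842.

Bonhomme, S., Jochmans, K. and Weidner, M. (2024). A Neyman-orthogonalization approach to the incidental parameter problem in likelihood models. arXiv:2412.10304.

Cattaneo, M., Jansson, M. and Newey, W. (2018). Inference in linear regression models with many covariates and heteroscedasticity. *JASA*, 113.

Fan, Z., Shen, Y., Wang, H. and Wu, Y. (2026). Empirical Bayes linear regression in high dimensions: Method of moments and sub-linear sample complexity. arXiv:2608.16771.

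Harshaw, C., Sävje, F. and Wang, Y. (2022). A general design-based framework and estimator for randomized experiments. arXiv preprint.

Hartley, H. O., Rao, J. N. K. and Kiefer, G. (1969). Variance estimation with one unit per stratum. *JASA*, 64.

Hoeffding, W. (1948). A class of statistics with asymptotically normal distribution. *Annals of Mathematical Statistics*, 19.

Hörmander, L. (1965). $L^2$ estimates and existence theorems for the $\bar\partial$ operator. *Acta Mathematica*, 113.

Kline, P. (2025). Branching fixed effects: A proposal for communicating uncertainty. arXiv:2512.08101.

Kline, P., Saggio, R. and Sølvsten, M. (2020). Leave-out estimation of variance components. *Econometrica*, 88.

Marcus, A., Spielman, D. and Srivastava, N. (2015). Interlacing families II: Mixed characteristic polynomials and the Kadison–Singer problem. *Annals of Mathematics*, 182.

Musco, C., Musco, C., Rosenblatt, L. and Singh, A. V. (2025). Sharper bounds for Chebyshev moment matching, with applications. *COLT*.

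Rao, C. R. (1970). Estimation of heteroscedastic variances in linear models. *JASA*, 65.

Schramm, T. and Weitz, B. (2015). Symmetric tensor completion from multilinear entries and learning product mixtures over the hypercube. arXiv:1506.03137.

*Semiparametric inference for empirical coefficient functionals with inconsistent high-dimensional nuisance estimates* (2026). arXiv:2612.26386.

Tian, K., Kong, W. and Valiant, G. (2017). Learning populations of parameters. *NeurIPS*.

Vinayak, R. K., Kong, W., Valiant, G. and Kakade, S. (2019). Maximum likelihood estimation for learning populations of parameters. *ICML*.

---

# Supplement

## S1 The Minimum-Norm Estimator

### S1.1 Multiaffine estimators (Lemma 4.1)

Write $\varepsilon=Y-\mu$. Because $F$ is multiaffine, $F(Y)=\sum_S\partial_SF(\mu)\,\varepsilon_S$. By independence, the products $\varepsilon_S$ with $S\neq\emptyset$ have mean zero and are uncorrelated, with variances $\prod_{i\in S}\operatorname{Var}Y_i$.

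The mean of $F(Y)$ is therefore $F(\mu)=f(\mu)$. The variance claims follow from $\|F_{\mu,j}\|^2=\sum_{|S|=j}(\partial_SF(\mu))^2$. ∎

### S1.2 The birthday inequality (Theorem 5.1)

Let $f\in\mathcal S_j$, and define $t_m=\sum_{|S|=m}\|\partial_Sf\|^2$. Then $t_0=\|f\|^2$ and $t_j=\|Af\|^2$. For $0\le m<j$,
$$
\begin{aligned}
(j-m)\,t_m&=\sum_{|S|=m}\sum_{i=1}^n\|\partial_i\partial_Sf\|^2&&\text{(by (2))}\\
&=(m+1)\,t_{m+1}+\sum_{|S|=m}\sum_{i\in S}\|\partial_i\partial_Sf\|^2&&\text{(separating } i\notin S)\\
&\le(m+1)\,t_{m+1}+mh\,(j-m)\,t_m&&\text{(by (3))}.
\end{aligned}
$$
Thus $t_{m+1}\ge\frac{j-m}{m+1}(1-mh)\,t_m$. The factors are positive, and their product over $m=0,\dots,j-1$ is $b_j$.

Now let $\bar x_r$ be a group mean in the balanced layout. Then $A\bar x_r^{\,j}$ is $j!\,T^{-j}$ times the sum of $x_S$ over the $j$-subsets of the group. Hence
$$
G\bar x_r^{\,j}=j!\,T^{-j}\tbinom Tj\,\bar x_r^{\,j}=b_j\,\bar x_r^{\,j}. \tag{S1}
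$$
Since $\|Af\|^2=\langle f,Gf\rangle$, this proves the equality claim. ∎

### S1.3 Properties of the extension (Lemma 5.2)

We have $\Pi Rf=GG^{-1}f=f$ and $\|Rf\|^2=\langle f,G^{-1}f\rangle$. The inequalities in (4) follow from the eigenvalue bounds for $G$.

The polynomial $H-R\Pi H$ lies in $\mathcal A_j\cap\ker\Pi$. It is therefore orthogonal to $A\mathcal S_j$, which contains $R\Pi H$. This gives the identity in (4). ∎

## S2 Precision and Consistency

### S2.1 The optimal variance (Theorem 6.1)

Fix $\mu$. The polynomial $y\mapsto\sum_{j=0}^k(Rf_{\mu,j})(y-\mu)$ is multiaffine and agrees with $f$ on $L$. Lemma 4.1 gives $V_*\le\sum_{j=1}^k\sigma^{2j}\|Rf_{\mu,j}\|^2$.

For the converse, let $\varphi$ be unbiased. There is a unique multiaffine $H$ with $H(x)=\varphi(\mu+x)$ on $\{-\sigma,\sigma\}^n$. For $x\in L$ with $|x|_\infty<\sigma$, consider the product distribution on $\mu+\{-\sigma,\sigma\}^n$ with mean $\mu+x$. Under it, $\mathrm E\,\varphi(Y)=H(x)$. Unbiasedness gives $H(x)=f(\mu+x)$ on an open subset of $L$, and hence on all of $L$.

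The homogeneous parts of $H$ thus satisfy $\Pi H_j=f_{\mu,j}$. Under the distribution with $x=0$, which belongs to $\mathcal P(\mu,\sigma)$, the identity in (4) gives
$$
\operatorname{Var}\varphi(Y)=\sum_{j\ge1}\sigma^{2j}\|H_j\|^2\ge\sum_{j=1}^k\sigma^{2j}\|Rf_{\mu,j}\|^2.
$$
The remaining claims follow from (4) and (S1). ∎

### S2.2 Bounded regression functions (Theorem 6.2)

Write $F=Rf=Ag$, where $g\in\mathcal S$ has degree at most $k$. We show that $F_{\mu,j}$ differs from $Rf_{\mu,j}$ by a remainder controlled by the higher degrees.

**Step 1: Expansion at $\mu$.** We have $F(y)=\big[\prod_i(1+y_i\partial_i)\,g\big](0)$. Each operator $1+\mu_i\partial_i$ is invertible on polynomials, by a terminating geometric series. Put $\tilde g=\prod_i(1+\mu_i\partial_i)\,g$, which belongs to $\mathcal S$ and has degree at most $k$. Then
$$
F(\mu+x)=\Big[\prod_i\big(1+x_i\partial_i(1+\mu_i\partial_i)^{-1}\big)\,\tilde g\Big](0).
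$$
Let $\tilde g_j$ be the homogeneous parts of $\tilde g$. For $1\le j\le k$, we obtain $F_{\mu,j}=A\tilde g_j+\rho_j$, where
$$
\rho_j=\sum_{d=1}^{k-j}\ \sum_{|S|=j}x_S\sum_{\gamma\in\mathbb N_0^S,\ |\gamma|=d}(-\mu)^\gamma\,\partial^\gamma\partial_S\,\tilde g_{j+d}.
$$

**Step 2: Size of the remainder.** The innermost sum has $\binom{j+d-1}{d}\le k^d/d!$ terms. Repeated use of (3) and (2), respectively, gives
$$
|\partial^\gamma\partial_S\tilde g_{j+d}|\le\sqrt{d!\,h^d}\,\|\partial_S\tilde g_{j+d}\|,\qquad
\sum_{|S|=j}\|\partial_S\tilde g_{j+d}\|^2\le\tbinom{j+d}{d}\|\tilde g_{j+d}\|^2 .
$$
Since $\binom{j+d}d\le k^d/d!$, setting $\tau=k^{3/2}\sqrt h\,|\mu|_\infty$ yields
$$
\|\rho_j\|\le\sum_{d=1}^{k-j}\tau^d\,\|\tilde g_{j+d}\|. \tag{S2}
$$

**Step 3: Recursion.** Because $F$ agrees with $f$ on $L$, we have $\Pi F_{\mu,j}=f_{\mu,j}$. That is,
$$
G\tilde g_j=f_{\mu,j}-\Pi\rho_j. \tag{S3}
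$$
It follows that $\|\tilde g_j\|\le(\|f_{\mu,j}\|+\|\rho_j\|)/b_k$.

Let $r_j$ denote the right side of (S2). Then $r_k=0$, and for $j<k$,
$$
r_j=\tau\big(\|\tilde g_{j+1}\|+r_{j+1}\big)\le\frac{2\tau}{b_k}\big(\|f_{\mu,j+1}\|+r_{j+1}\big).
$$
Iterating gives $\sigma^j\|\rho_j\|\le\sum_{d=1}^{k-j}\lambda^d\sqrt{s_{j+d}}$. By Minkowski's inequality,
$$
\sum_{j=1}^k\sigma^{2j}\|\rho_j\|^2\le(\lambda+\dots+\lambda^{k-1})^2\sum_{j=2}^ks_j. \tag{S4}
$$

**Step 4: Conclusion.** Applying $R$ to (S3) gives $F_{\mu,j}-Rf_{\mu,j}=\rho_j-R\Pi\rho_j$. We use the identity in (4), first for $H=F_{\mu,j}$ and then for $H=\rho_j$, to get
$$
\|F_{\mu,j}\|^2=\|Rf_{\mu,j}\|^2+\|\rho_j-R\Pi\rho_j\|^2\le\|Rf_{\mu,j}\|^2+\|\rho_j\|^2.
$$
Lemma 4.1, Theorem 6.1 and (S4) complete the proof. ∎

### S2.3 The leverage threshold (Corollary 6.3)

We use a standard pair of distributions with matching moments.

**Lemma S1.** *For $k\ge2$, there are distributions $\nu_0,\nu_1$ on $[-1,1]$ whose first $k-1$ moments agree, whose $k$th moments differ, and which satisfy $W_1(\nu_0,\nu_1)\ge1/(2k)$.*

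*Proof.* For $e\in\{0,1\}$, let $\alpha_e$ be uniform on $\{(2l+e)\pi/k:0\le l<k\}$, and let $\nu_e$ be the law of $\cos\alpha_e$. Then $\mathrm E\cos(m\alpha_e)$ is zero for $1\le m<k$ and equals $(-1)^e$ for $m=k$. Since $\cos m\alpha$ is a polynomial of degree $m$ in $\cos\alpha$, the claims about moments follow.

Fold the angles into $[0,\pi]$. An angle $\alpha$ of $\nu_0$ and an angle $\beta$ of $\nu_1$ differ by at least $\pi/k$. By concavity of the sine,
$$
|\cos\alpha-\cos\beta|=2\sin\tfrac{\alpha+\beta}2\,\sin\tfrac{|\alpha-\beta|}2\ge\frac{\sin\alpha}{k}.
$$
For $k\ge3$, this gives $W_1\ge\mathrm E[\sin^2\alpha_0]/k=1/(2k)$. For $k=2$, the distance is $1$. ∎

*Proof of Corollary 6.3.* By (5), we have $s_j\le C(k)\,h^{j-1}/n$. Part (a) then follows from Theorems 6.1 and 6.2.

For part (b), take groups of $T=k-1$ outcomes in $\{-1,1\}$, and draw the group means independently from $\nu_e$. The probability of any outcome pattern in a group is a polynomial of degree $k-1$ in the group mean. The data therefore have the same distribution for $e=0$ and $e=1$.

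By the law of large numbers, the estimand converges in probability to the $k$th moment of $\nu_e$. A uniformly consistent estimator would have to converge to two different limits. ∎

## S3 The Equivariant Estimator

### S3.1 Preliminaries

The squared norm of an array of polynomials is the sum of the squared norms of its entries. Operators act on arrays entrywise. Let $u_{ai}$ be the $i$th coordinate of $u_a$, so that $\sum_au_{ai}u_{ai'}=P_{ii'}$.

For an array $\eta=(\eta_a)_{a=1}^p$ of homogeneous polynomials of degree $r$, define
$$
(Z\eta)_i=\partial_i\sum_au_{ai}\eta_a,\qquad i\in[n].
$$
The adjoint is $(Z^*\zeta)_a=\sum_iu_{ai}x_i\zeta_i$. By the Cauchy–Schwarz inequality and (2),
$$
\|Z\eta\|^2\le\sum_iP_{ii}\sum_a\|\partial_i\eta_a\|^2\le rh\,\|\eta\|^2. \tag{S5}
$$

If $\eta$ is multiaffine, separating the monomials that contain a square gives
$$
\sum_a\ell_a\eta_a=D^*\eta+\sum_ix_i^2\,(Z\eta)_i. \tag{S6}
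$$
Each $(Z\eta)_i$ is multiaffine and free of $x_i$. The last sum is therefore orthogonal to $\mathcal A$ and has squared norm $2\|Z\eta\|^2$.

### S3.2 Unbiasedness, equivariance and the bound (6)

Call an array $\eta$ *closed* if $D_a\eta_b=D_b\eta_a$ for all $a,b$.

**Lemma S2.** *If $\eta\in\mathcal A_r^p$ is closed, then $\|D^*\eta\|^2\ge(1-2rh)\|\eta\|^2$.*

*Proof.* The operator identity $D_a\ell_b=\ell_bD_a+\delta_{ab}$ gives
$$
\Big\|\sum_a\ell_a\eta_a\Big\|^2=\|\eta\|^2+\sum_{a,b}\langle D_b\eta_a,D_a\eta_b\rangle\ge\|\eta\|^2,
$$
where the inequality uses closedness. Now apply (S6) and (S5). ∎

We prove by induction on $j\le k$ that, for $f\in\mathcal S_j$,
$$
D_aU_jf=U_{j-1}D_af\qquad\text{and}\qquad\Pi U_jf=f. \tag{S7}
$$
Let $\omega_a=U_{j-1}D_af$ and $F=U_jf$. The array $\omega$ is closed, trivially for $j=1$ and by the induction hypothesis otherwise.

The operators $B$ and $D^*$ have the same range, so $BF=D^*\omega$. Thus $DF-\omega$ is a closed array in the kernel of $D^*$, and Lemma S2 shows that it vanishes. Next, $D_a\Pi F=\Pi\omega_a=D_af$. An element of $\mathcal S_j$ with $j\geq1$ is determined by its gradient, so $\Pi F=f$. This proves (S7).

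Translation by $\mu\in L$ is the operator $\exp(\partial_\mu)$, and $\partial_\mu$ is a linear combination of the $D_a$. Hence (S7) gives $(Uf)_{\mu,j}=U_jf_{\mu,j}$. Unbiasedness and the variance bound in Theorem 7.1 follow from Lemma 4.1.

Applying Lemma S2 to $DH$ for $H\in\mathcal A_j$ gives $\|BH\|^2\ge(1-2(j-1)h)\langle H,BH\rangle$. The nonzero eigenvalues of $B$ on $\mathcal A_j$ are thus at least $1-2(j-1)h$. Since $F$ lies in the range of $B$,
$$
(1-2(j-1)h)\,\|F\|^2\le\|DF\|^2=\|\omega\|^2\le j\,\|U_{j-1}\|_{\mathrm{op}}^2\,\|f\|^2.
$$
Iterating proves (6). ∎

### S3.3 The bound (7)

The factor $j!$ in (6) arises because we used only the smallest nonzero eigenvalue of $B$. To remove it, we compare $B$ with the operator
$$
N=\sum_a\ell_aD_a
$$
in a scale of Sobolev norms. The operator $N$ acts on all polynomials and measures their degree along $L$. It is self-adjoint with nonnegative integer eigenvalues, and $D_aN=(N+1)D_a$.

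Let $D^mF$ be the array $(D_{a_1}\cdots D_{a_m}F)$ indexed by $[p]^m$. For integers $q\ge0$, define
$$
|F|_q^2=\sum_{m=0}^q\frac1{m!}\binom qm\|D^mF\|^2 .
$$
For any polynomial $\phi$, we have $\sum_a\ell_a\phi(N)D_a=N\phi(N-1)$. It follows that $\|D^mF\|^2=m!\,\langle F,\binom NmF\rangle$, and Vandermonde's identity gives $|F|_q^2=\langle F,\binom{N+q}qF\rangle$. In particular,
$$
\sum_a|D_aF|_{q+1}^2=\Big\langle F,N\tbinom{N+q}{q+1}F\Big\rangle=\frac{|NF|_q^2}{q+1}. \tag{S8}
$$

**Lemma S3.** *Let $F\in\mathcal A_j$ with $j\ge1$ and $2(j-1)h<1$. For every integer $q\ge0$,*
$$
|BF|_q\ge\Big(1-2(j-1)h-h\sqrt{(j-1)q}\Big)\,|NF|_q .
$$

*Proof.* Put $\kappa=(j-1)h$, $z_m=\|D^mNF\|$ and $z_{-1}=0$. We first show that, for every $m\ge0$,
$$
\|D^mBF\|\ge(1-2\kappa)\,z_m-mh\sqrt{j-1}\;z_{m-1}. \tag{S9}
$$
We may assume $z_m>0$, which implies $m\le j$. Let $\eta=D^mF$, so that $z_m=\|(N+m)\eta\|$.

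**Step 1: Commuting the derivatives.** By (S6), we have $N=B+K$ on $\mathcal A$, where $KH=\sum_ix_i^2\,(ZDH)_i$. When $m$ derivatives are applied to $KF$, at most two can fall on $x_i^2$. Leibniz's rule gives
$$
D^mBF=(B+m)\eta-2\sum_{s=1}^mX_s-2\sum_{1\le s<t\le m}X_{st}.
$$
The entries of these arrays at $(a_1,\dots,a_m)$ are
$$
X_s=\sum_iu_{a_si}\,x_i\,(ZDF_s)_i,\qquad X_{st}=\sum_iu_{a_si}\,u_{a_ti}\,(ZDF_{st})_i .
$$
Here $F_s$ is $D_{a_1}\cdots D_{a_m}F$ with the $s$th derivative omitted, and $F_{st}$ omits the $s$th and the $t$th.

**Step 2: The two error terms.** The array $X_s$ results from applying $Z^*Z$ to the $s$th index of $\eta$. By (S5), $\|X_s\|\le\kappa\|\eta\|$.

The symmetric matrix $(P_{ii'}^2)$ has nonnegative entries and row sums $P_{ii}\le h$. Hence, for any array $(\zeta_i)$,
$$
\sum_{a,b}\Big\|\sum_iu_{ai}u_{bi}\zeta_i\Big\|^2=\sum_{i,i'}P_{ii'}^2\,\langle\zeta_i,\zeta_{i'}\rangle\le h\,\|\zeta\|^2 .
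$$
Together with (S5), this gives $\|X_{st}\|\le h\sqrt{j-1}\,\|D^{m-1}F\|$. Since $(m-1)\|D^{m-1}F\|\le z_{m-1}$, we obtain
$$
2\sum_{s<t}\|X_{st}\|\le mh\sqrt{j-1}\;z_{m-1}.
$$

**Step 3: The main term.** The decomposition $(N+m)\eta=(B+m)\eta+K\eta$ is orthogonal. By (S5) and (S6), $\|K\eta\|^2\le2\kappa\|D\eta\|^2=2\kappa\langle\eta,N\eta\rangle$. Therefore,
$$
\|(B+m)\eta\|\ge\frac{\|(B+m)\eta\|^2}{z_m}\ge z_m-\frac{2\kappa\,\langle\eta,N\eta\rangle}{z_m}.
$$
To obtain (S9), it remains to check that $\langle\eta,N\eta\rangle+m\|\eta\|z_m\le z_m^2$. For $m=0$, this holds because $N\le N^2$. For $m\ge1$,
$$
\begin{aligned}
\langle\eta,N\eta\rangle+m\|\eta\|z_m&\le\langle\eta,N\eta\rangle+\tfrac12m^2\|\eta\|^2+\tfrac12z_m^2&&\text{(AM–GM)}\\
&\le z_m^2&&(\text{since }(N+m)^2\ge2N+m^2).
\end{aligned}
$$

**Step 4: Summation.** The weights $w_m=\binom qm/m!$ satisfy $m^2w_m=(q-m+1)\,w_{m-1}\le q\,w_{m-1}$ for $1\le m\le q$. By (S9) and Minkowski's inequality,
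$$
(1-2\kappa)\,|NF|_q\le|BF|_q+h\sqrt{(j-1)q}\;|NF|_q ,
$$
which is the claim. ∎

*Proof of (7).* The operator $U_j$ does not depend on $k$, so it suffices to bound $U_k$ when $\delta=\frac94(k-1)h<1$. We show by induction on $j=1,\dots,k$ that
$$
\|U_j^*\xi\|^2\le(1-\delta)^{-2(j-1)}\binom kj^{-1}|\xi|_{k-j}^2\qquad\text{for all }\xi\in\mathcal A_j. \tag{S10}
$$
For $j=1$, we have $U_1^*=\Pi$ and $|\xi|_{k-1}^2\ge k\|\Pi\xi\|^2$, as required.

Let $j\ge2$, and put $q=k-j$ and $F=B^+\xi$. Since $\sqrt{(j-1)q}\le(j-1)/4+q$, Lemma S3 gives $|NF|_q\le|BF|_q/(1-\delta)$.

The polynomial $BF$ is the projection of $\xi$ onto the orthogonal complement of $\ker D$ in $\mathcal A_j$. Thus $\|BF\|\le\|\xi\|$, and $D^mBF=D^m\xi$ for $m\ge1$. It follows that $|BF|_q\le|\xi|_q$, and so
$$
|NF|_q\le\frac{|\xi|_q}{1-\delta}. \tag{S11}
$$

Taking adjoints in Definition 2 gives $U_j^*\xi=\sum_a\ell_a\,U_{j-1}^*D_aF$. The map $(g_a)\mapsto\sum_a\ell_ag_a$ from $\mathcal S_{j-1}^p$ to $\mathcal S_j$ is adjoint to the gradient, so its norm is $\sqrt j$. Write $C_j$ for the constant in (S10). Then
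$$
\begin{aligned}
\|U_j^*\xi\|^2&\le j\,C_{j-1}\sum_a|D_aF|_{q+1}^2&&\text{(induction hypothesis)}\\
&=\frac{j\,C_{j-1}}{k-j+1}\,|NF|_q^2&&\text{(by (S8))}\\
&\le C_j\,|\xi|_q^2&&\text{(by (S11))}.
\end{aligned}
$$
This proves (S10). Its case $j=k$ is (7), because $|\xi|_0=\|\xi\|$. ∎

*Proof of Corollary 7.2.* Apply the inequality $(1-t)^{-1}\le e^{2t}$, valid for $0\le t\le1/2$, to (7). The last step uses $\sum_js_j\le V_*$ from Theorem 6.1. ∎

## S4 The Distribution of the Effects

### S4.1 Upper bound (Theorem 8.1(a))

Let
$$
k=\Big\lfloor\min\Big\{\frac2{9h},\ \frac{\sqrt{\log J_*}}{16\,\sigma\sqrt v}\Big\}\Big\rfloor .
$$
If $k=0$, the claim holds for any $\hat\nu$ on $[-1,1]$ once $C$ is large enough. Otherwise, it suffices to achieve risk $O(1/k+J_*^{-1/2})$.

Define the polynomials $g_l(x)=\cos(l\arccos(x/2))$. For distributions on $[-1,1]$, put
$$
\Delta(\nu',\nu)^2=\sum_{l=1}^k\frac1{l^2}\Big(\int g_l\,d(\nu'-\nu)\Big)^2 .
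$$

**Step 1: From moments to distributions.** If $\psi$ is 1-Lipschitz, then $t\mapsto\psi(2\cos t)$ is even, periodic and 2-Lipschitz. Convolve it with Jackson's kernel, an even probability density that is a trigonometric polynomial of degree at most $k$ with first absolute moment $O(1/k)$.

The result is a 2-Lipschitz function $\sum_{l=0}^ka_l\cos lt$ that approximates $\psi(2\cos t)$ uniformly within $O(1/k)$. Parseval's identity gives $\sum_ll^2a_l^2\le8$. By Kantorovich duality and the Cauchy–Schwarz inequality,
$$
W_1(\nu',\nu)\le O(1/k)+\sqrt8\,\Delta(\nu',\nu). \tag{S12}
$$

**Step 2: Estimating the moments.** The derivative of $\arccos(z/2)$ has modulus at most one on the complex disc $|z|\le3/2$. Hence $|g_l(z)|\le e^{l\rho}$ within distance $\rho\le1/2$ of $[-1,1]$. For $1\le j\le l$ and $x\in[-1,1]$, Cauchy's estimate with $\rho=j/(2l)$ gives
$$
|g_l^{(j)}(x)|\le j!\,e^{j/2}(2l/j)^j\le(4l)^j .
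$$

For $l\le k$, let $\hat m_l$ be the equivariant estimator of $\int g_l\,d\nu$. By (7), $\|U_j\|_{\mathrm{op}}^2\le4^j$ for $j\le k$. Our choice of $k$ also ensures $64k^2\sigma^2v\le\frac14\log J_*$. Theorem 7.1 and (5) therefore give
$$
\operatorname{Var}\hat m_l\le\frac{\exp(64\,l^2\sigma^2v)-1}{J_*}\le64\,l^2\sigma^2v\,J_*^{-3/4}.
$$
Summing over $l$,
$$
\sum_{l=1}^k\frac{\operatorname{Var}\hat m_l}{l^2}\le\frac{\log J_*}{4k\,J_*^{3/4}}\le\frac1{k\sqrt{J_*}}.
$$

**Step 3: Matching the moments.** Let $\hat\nu$ be a measurable minimizer of $\sum_{l=1}^kl^{-2}(\int g_l\,d\nu'-\hat m_l)^2$ over distributions $\nu'$ on $[-1,1]$. Since $\nu$ is feasible, the triangle inequality and Jensen's inequality give
$$
\mathrm E\,\Delta(\hat\nu,\nu)\le2\big(k\sqrt{J_*}\big)^{-1/2}\le\frac1k+\frac1{\sqrt{J_*}}.
$$
The claim now follows from (S12). ∎

### S4.2 Lower bound (Theorem 8.1(b))

Let $m=\min\{T,\lceil2\log_2J\rceil\}$ and $w=\frac14\sqrt{m/T}$. Take the distributions of Lemma S1 with $k=m+1$, and scale them by $w$. The resulting priors $\pi_0,\pi_1$ share their first $m$ moments and satisfy $W_1(\pi_0,\pi_1)\ge w/(2m+2)$. Draw the group means independently from $\pi_e$.

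A group with mean $\theta$ has density $\sum_S\theta^{|S|}y_S$ relative to the uniform distribution on $\{-1,1\}^T$. The squared $L^2$ distance between the two mixture densities of one group is thus at most
$$
\sum_{l=m+1}^T\binom Tl(2w^l)^2\le4\sum_{l>m}\Big(\frac{\mathrm eTw^2}{l}\Big)^l\le\frac43\,4^{-m},
$$
and it is zero if $m=T$. The total variation distance between the two distributions of the full data is consequently at most $1/J\le1/2$.

By the triangle inequality for $W_1$, every estimator therefore satisfies $\mathrm E\,W_1(\hat\nu,\pi_e)\ge w/(8m+8)$ for at least one $e\in\{0,1\}$.

Writing $W_1$ as the $L^1$ distance between distribution functions gives $\mathrm E\,W_1(\nu,\pi_e)\le w/\sqrt J$. Since $m\le\lceil2\log_2J\rceil$, this is at most $w/(16m+16)$ once $J$ exceeds an absolute constant. The worst-case risk is then at least
$$
\frac{w}{16(m+1)}\ge\frac1{128\sqrt{mT}}\ge c\Big(\frac1T+\frac1{\sqrt{T\log J}}\Big).
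$$
This completes the proof. ∎
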